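\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{asp}{Assumption}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\wdt}{\widetilde}

\begin{document}
\title[Ergodicity of a stochastic compressible fluid]{Unique ergodicity of the one-dimensional stochastic compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
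We study a viscous barotropic gas in an interval, stirred by a force that is white in time. For every pressure law $A\rho^\gamma$ with $\gamma\ge1$, and for forces of any size, we show that there is an invariant probability measure. If the force excites a sufficiently large finite number of Fourier modes, this measure is unique and attracts the law of every solution faster than any power of time. The system does not smooth the density, and the density can come arbitrarily close to vacuum. We handle both problems with a feedback coupling that is stopped at an exponentially decaying threshold, a device we adapt from stochastic population dynamics.
\end{abstract}
\maketitle

\section{Introduction}\label{s:int}

A fluid that is stirred at random gains energy from the force and loses it through viscosity. One expects it to settle into a statistical equilibrium that does not depend on the initial state. This expectation is what justifies replacing ensemble averages by time averages. In mathematical terms, the equations of motion should have exactly one invariant probability measure.

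For incompressible flow in two dimensions this is well understood; see \cite{EMS01,HM06,KS12}. A common method is to steer one solution towards another by a control acting on the forced modes, and then to remove the control by Girsanov's theorem. This method, known as asymptotic coupling, applies to many dissipative equations \cite{H02,DO05,GMR17}.

Much less is known for compressible flow. Stochastic equations for a one-dimensional gas go back at least to \cite{TF97}, and the existence theory in higher dimensions is presented in \cite{BFH18}. Stationary weak solutions are constructed in \cite{BFHM19}, and ergodic averages for open fluid systems are studied in \cite{FFH21}. The work closest to ours is that of Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT21}. They consider the system \eqref{main} below with linear pressure, $\gamma=1$, and prove that an invariant measure exists. To our knowledge, its uniqueness has remained open, as have convergence to equilibrium and the existence of an invariant measure for strong solutions when $\gamma>1$.

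There are two obstacles. The continuity equation has neither noise nor diffusion, so fine oscillations of the density are not damped faster than coarse ones. Moreover, the rate at which they are damped is proportional to the pressure, and so it degenerates near vacuum.

Our starting point is a paper on a different subject. Hening, Hieu, Nguyen and Nguyen \cite{HHNN23} prove extinction in a plankton model that lacks the usual dissipativity. They couple two solutions by feedback until the first time an error crosses an exponentially decaying threshold, and they show that with high probability this time is infinite. The cost of their change of measure involves reciprocals of population densities. These do no harm, because they grow more slowly than the threshold decays. We use the same mechanism, with vacuum in the role of the extinction boundary.

This paper makes two contributions. The first is a set of moment bounds, uniform in time, which give an invariant measure for all $\gamma\ge1$. The second and main one is that finitely many forced modes make this measure unique and mixing. No smallness is required of the force or of the initial data.

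Section \ref{s:setup} contains the statements and Section \ref{s:sketch} outlines the argument. The moment bounds are proved in Section \ref{s:mom}. In Section \ref{s:coup} we build the coupling and obtain existence. Uniqueness and mixing are proved in Section \ref{s:mix}.

\subsection{Setup and results}\label{s:setup}

The density $\rho$ and the velocity $u$ of the gas satisfy, for $x\in(0,1)$,
\begin{equation}\label{main}
\begin{aligned}
&\partial_t\rho+\partial_x(\rho u)=0,\\
&d(\rho u)+\partial_x(\rho u^2+A\rho^\gamma)\,dt=\partial_x^2u\,dt+\rho\sum_{i\ge1}\sigma_i(x)\,dW_i(t),\\
&u(t,0)=u(t,1)=0.
\end{aligned}
\end{equation}
Here the $W_i$ are independent Brownian motions with respect to a filtration $(\F_t)$. We write $\sigma\,dW$ for the sum and $|\sigma|^2=\sum_i\sigma_i^2$. The following is in force throughout.

\begin{asp}\label{asp}
We have $A>0$, $\gamma\ge1$, $\sigma_i\in H^2\cap H^1_0$, and $\sum_i\|\sigma_i\|_{H^2}^2\le B<\infty$.
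\end{asp}

\begin{rem}
A general viscosity $\nu>0$ is reduced to $1$ by rescaling time and velocity. This replaces $A$ by $\nu^{-2}A$ and $\sigma$ by $\nu^{-3/2}\sigma$.
\end{rem}

As in \cite{CGT21}, the state space is
$$
\CX=\Big\{z=(\rho,u)\in H^1\times H^1_0:\ \min\rho>0,\ \int_0^1\rho\,dx=1\Big\}.
$$
We give it the metric $d(z,z')=\|\rho-\rho'\|_{L^2}+\|u-u'\|_{L^2}$, which generates the same Borel sets as the $H^1$ norm. A \emph{solution} is an adapted $\CX$-valued process $z_t$ that is continuous in $H^1\times H^1$, has $u\in L^2_{\rm loc}([0,\infty);H^2)$, and satisfies \eqref{main}. Let $\Pi(v)=A\int_1^v(1-s^{-\gamma})\,ds\ge0$ and
$$
\CE=\int\rho\Big(\frac{u^2}2+\Pi(1/\rho)\Big)dx,\quad
Q^2=\int\frac{\rho_x^2}{\rho^3}\,dx,\quad R=\max\rho,\quad
I=\int u_x^2\,dx,\quad D=\int\frac{u_{xx}^2}{\rho}\,dx.
$$
We measure the size of a state by
$$U=1+\CE+Q^2+R+I.$$
We will see that $e^{-Q}\le\rho\le e^Q$. Hence each set $\{U\le L\}$ is bounded in $H^1\times H^1$ and stays away from vacuum. By lower semicontinuity it is compact in $(\CX,d)$.

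Our first result says that the gas forgets the size of its initial state after a time proportional to that size.

\begin{thm}\label{thm1}
For each $z\in\CX$ there is a unique solution with $z_0=z$, and the solutions form a strong Markov process. There is $C_*=C_*(A,\gamma,B)$ such that, for every $k\ge1$,
\begin{equation}\label{e-thm1}
\E_z\Big(\sup_{t\le s\le t+1}U(z_s)+\int_t^{t+1}D\,ds\Big)^k\le
\begin{cases}
C_{k,L}&\text{if } U(z)\le L \text{ and } t\ge0,\\
C_k&\text{if } t\ge C_*U(z).
\end{cases}
\end{equation}
The constants depend on the noise only through $B$.
\end{thm}

Denote the transition semigroup by $P_t$. The next result needs no nondegeneracy.

\begin{thm}\label{thm2}
There is an invariant probability measure on $\CX$. Every such measure $\mu$ satisfies $\int U^k\,d\mu\le C_k$ for all $k$.
\end{thm}

We say that the noise \emph{excites $N$ modes} if each function $\sin(\pi jx)$, $1\le j\le N$, equals $\sum_ic_i\sigma_i$ for some $c\in\ell^2$. The main result is the following.

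\begin{thm}\label{thm3}
There is $N=N(A,\gamma,B)$ such that, if the noise excites $N$ modes, then \eqref{main} has exactly one invariant probability measure $\mu$ on $\CX$. For all $k$ and $L$ there is a constant $C$ such that
\begin{equation}\label{e-thm3}
|P_tf(z)-\mu(f)|\le Ct^{-k},\qquad t\ge1,\quad U(z)\le L,
\end{equation}
for every $f:\CX\to[-1,1]$ that is $1$-Lipschitz for $d$. Moreover, for every $z\in\CX$ the occupation measures $\frac1t\int_0^t\delta_{z_s}\,ds$ converge weakly to $\mu$ almost surely.
\end{thm}

For the standard choice $\sigma_i=b_i\sin(\pi ix)$ with $\sum_i i^4b_i^2<\infty$, the conclusions are as follows.
\begin{center}
\begin{tabular}{|m{4.6cm}|m{9.6cm}|}
\hline
Arbitrary $b_i$ & An invariant measure exists, and $U$ has all moments under it.\\ \hline
$b_i\ne0$ for $i\le N(A,\gamma,B)$ & The invariant measure is unique and mixing is faster than any power. The other $b_i$ may vanish.\\ \hline
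$b_i\neq0$ for all $i$ & Uniqueness and mixing hold for all $A>0$, all $\gamma\ge1$ and every viscosity.\\ \hline
\end{tabular}
\end{center}

\begin{rem}
We do not obtain an exponential rate. We also do not treat a number of forced modes that is independent of the parameters, as \cite{HM06} does for incompressible flow.
\end{rem}

\subsection{Sketch of the proofs and main difficulties}\label{s:sketch}

Our estimates give moments of $\log\min\rho$, but not of $1/\min\rho$. A stability estimate whose growth rate involves $1/\min\rho$ is therefore of no use to us. The same quantity is harmless as a prefactor, since it grows subexponentially in time. The proof is arranged so that it appears only in that position.

We compare two solutions at equal values of the mass coordinate. Let $\xi$ be the difference of their particle positions and $r$ the relative difference of their specific volumes. A strong feedback damps $\xi$ and the velocity difference. What remains is the rapidly oscillating part of $r$, which decays along particle paths at a rate proportional to the pressure. The norm $\int\rho r^2dx$ sees this decay but is too weak near vacuum. The norm $\int r^2dx$ is strong enough, but it can grow at the rate $u_x$. We interpolate between them with a weight that is bounded above and below, and is close to $\rho$ except at extreme densities. This gives a functional $V$ whose growth rate is negative on average and contains no negative power of $\rho$ (Lemma \ref{lmV}).

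That estimate holds only while $|r|\le\frac12$, and the cost of the feedback does involve $1/\min\rho$. Here we follow \cite{HHNN23} and stop when $V$ crosses a decaying exponential. Until then $r$ is uniformly small and the total cost is small. Conversely, while $r$ is small, $V$ decays faster than the threshold. So with high probability we never stop (Proposition \ref{prop}).

Finally, during a long period of weak noise any two solutions come close to the rest state, where the coupling can be started. The resulting rate, faster than any power, is of the kind obtained for the damped Schr\"odinger equation in \cite{DO05}.

\section{Proof of Theorem \ref{thm1}}\label{s:mom}

From now on we use the mass coordinate $y=\int_0^x\rho\,dx'\in[0,1]$. Let $X(t,y)$ be the corresponding position, $v=X_y=1/\rho$ and $\theta=\log v$. A subscript $t$ on a field denotes the time derivative at fixed $y$. We keep the notation $f_x=f_y/v$ and $dx=v\,dy$, and write $\|f\|^2=\int f^2dy$ and $\|f\|_x^2=\int f^2dx$. Then \eqref{main} becomes
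\begin{equation}\label{lag}
v_t=u_y,\qquad du=F_y\,dt+\sigma(X)\,dW,\qquad F=u_x-p,\qquad p=Av^{-\gamma}.
\end{equation}
(After subtracting $\sum_i\sigma_iW_i$ from $u$, this is the usual deterministic change of variables.) We have
$$X_t=u,\qquad \theta_t=u_x=F+p,\qquad Q=\|\theta_y\|,\qquad D=\|(u_x)_y\|^2.$$
Since $\int v\,dy=1$ and $\int u_x\,dx=0$, both $\theta$ and $u_x$ vanish somewhere. Therefore
\begin{equation}\label{elem}
\|\theta\|_\infty\le Q,\qquad \|u\|^2\le I\le\|u_x\|_\infty^2\le D.
\end{equation}
Unless we say otherwise, constants $c,C>0$ depend only on $A,\gamma,B$ and on their subscripts.

Local solutions are obtained in the standard way. Given an adapted process $\bar u$ in $L^2(\Omega;C([0,T];H^1_0)\cap L^2(0,T;H^2))$, put $\bar v=v(0)+\int_0^t\bar u_y\,ds$ and $\bar X=\int_0^y\bar v\,dy'$, and solve
$$
du=\Big(\frac{u_y}{v(0)}\Big)_ydt+\vartheta\Big[\Big(\frac{\bar u_y}{\bar v}-\frac{\bar u_y}{v(0)}-A\bar v^{-\gamma}\Big)_ydt+\sigma(\bar X)\,dW\Big].
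$$
Here $\vartheta$ is a Lipschitz function of $\|\bar u\|_{L^2(0,t;H^2)}$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The linear operator is self-adjoint with domain $H^2\cap H^1_0$, so it has maximal $L^2$ regularity. Where $\vartheta\ne0$ we have $\|\bar v-v(0)\|_{H^1}\le2\sqrt T$. As $H^1$ is an algebra, the map $\bar u\mapsto u$ has Lipschitz constant $O(\sqrt T)$. This gives a unique maximal solution, whose lifetime can be finite only if $\|\theta_y\|+\|u_y\|$ is unbounded.

We next collect three estimates. Formula \eqref{rep} is a stochastic form of the representation of Kazhikhov and Shelukhin \cite{KaS77}.

\begin{lm}\label{lm1}
The following hold up to the lifetime of the solution.
\begin{enumerate}
\item There is a functional $S>0$ with $1+\CE/2\le S^2\le C(1+\CE)$ and
$$dS\le(C-c_0S)\,dt+dM_1,\qquad d\langle M_1\rangle\le C\,dt,$$
where $c_0>0$ and $M_1$ is a martingale.
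\item The field $Y(t)=\int_0^tF\,ds$ satisfies
\begin{equation}\label{eY}
Y(t)-Y(s)=b(t)-b(s)-M(t)+M(s)-\int_s^t\bar p\,ds'.
\end{equation}
Here $|b|\le\|u\|$ and $b_y=u$, the process $\bar p$ does not depend on $y$ and obeys $A\le\bar p\le CS^2$, and $M$ is an $H^1$-valued martingale with $d\langle M\rangle\le C\,dt$. With $\Phi(s,t)=\exp(-\gamma\int_s^tp\,ds')$ we have, for $t_0\le t$,
\begin{align}
v^\gamma(t)&=v^\gamma(t_0)e^{\gamma(Y(t)-Y(t_0))}+\gamma A\int_{t_0}^te^{\gamma(Y(t)-Y(s))}ds,\label{rep}\\
\theta_y(t)&=\Phi(t_0,t)\big(\theta_y(t_0)+Y_y(t)-Y_y(t_0)\big)
+\gamma\int_{t_0}^tp(s)\Phi(s,t)\big(Y_y(t)-Y_y(s)\big)ds.\label{repy}
\end{align}
\item For a local martingale $M_2$ with $d\langle M_2\rangle\le CI\,dt$,
\begin{equation}\label{eI}
dI+\tfrac12D\,dt\le C(1+R^2\CE^5+R^{2\gamma}Q^2)\,dt+dM_2.
\end{equation}
\end{enumerate}
\end{lm}

\begin{proof}
(1) It\^o's formula and integration by parts give
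\begin{align*}
d\CE&=\Big(-I+\frac12\int|\sigma(X)|^2dy\Big)dt+\int u\,\sigma(X)\,dy\,dW,\\
d\int\big(u(X-y)-\theta\big)dy&=\Big(\|u\|^2-\int\Pi'(v)(v-1)\,dy\Big)dt+\int(X-y)\sigma(X)\,dy\,dW.
\end{align*}
In the second line we used $F(v-1)=u_y-\theta_t-p(v-1)$ and $\int(v-1)\,dy=0$. By convexity, $\Pi'(v)(v-1)\ge\Pi(v)$. Since $\gamma\ge1$,
$$0\le-\int\theta\,dy=\int(v-1-\log v)\,dy\le A^{-1}\int\Pi(v)\,dy.$$
Thus $S^2=2+\CE+\frac12\int(u(X-y)-\theta)\,dy$ satisfies the stated two-sided bound. By \eqref{elem} its drift is at most $C-\CE/2$, and its quadratic variation grows at rate at most $CS^2$. Now apply It\^o's formula to the square root.

(2) Let $\mathsf k(t,y,y')=X(t,y')-\mathbf 1_{\{y'>y\}}$, so that $|\mathsf k|\le1$. Set
$$
b=\int\mathsf k\,u\,dy',\qquad dM=\int\mathsf k\,\sigma(X)\,dy'\,dW,\qquad\bar p=\|u\|^2+\int p\,dx,
$$
with $M(0)=0$. Then $b_y=u$ and $dM_y=\sigma(X)\,dW$. Since $\int\mathsf kF_{y'}\,dy'=F-\int F\,dx=F+\int p\,dx$, we get $db=(F+\bar p)\,dt+dM$, which is \eqref{eY}. The bounds on $\bar p$ follow from $\int p\,dx=A+(\gamma-1)\int\Pi\,dy$. Formulas \eqref{rep} and \eqref{repy} solve the linear equations
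$$(v^\gamma)_t=\gamma Fv^\gamma+\gamma A,\qquad (\theta_y-Y_y)_t=-\gamma p\,\theta_y.$$
For the second we also use $\Phi(t_0,t)+\gamma\int_{t_0}^tp(s)\Phi(s,t)\,ds=1$.

(3) It\^o's formula for $I=\int u_y^2v^{-1}dy$ reads
$$
dI=\Big(-2\int(u_x)_yF_y\,dy-\int u_x^3\,dx+\int|\sigma'|^2dx\Big)dt+2\int u_x\sigma'\,dx\,dW.
$$
The first term is at most $-D+\|p_y\|^2\le-D+CR^{2\gamma}Q^2$. We also have $\|u_x\|_\infty^2\le2I^{1/2}(RD)^{1/2}$ and $I=-\int u\,(u_x)_y\,dy\le(2\CE D)^{1/2}$. Hence
$$
\Big|\int u_x^3\,dx\Big|\le\|u_x\|_\infty I\le CR^{1/4}\CE^{5/8}D^{7/8}\le\tfrac12D+CR^2\CE^5.\qedhere
$$
\end{proof}

We will use the following tail bound. If $\mathcal M$ is a continuous Hilbert-valued martingale with $\mathcal M(0)=0$ and scalar quadratic variation $\langle\mathcal M\rangle_T\le q$, then
\begin{equation}\label{gauss}
\PP\Big\{\sup_{t\le T}|\mathcal M(t)|\ge\lambda\Big\}\le2e^{-\lambda^2/(2q)}.
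\end{equation}
It holds because $\cosh(\beta|\mathcal M|)e^{-\beta^2\langle\mathcal M\rangle/2}$ is a supermartingale for every $\beta$; compare \cite{P94}.

\begin{proof}[Proof of Theorem \ref{thm1}]
The martingales $M_1$ and $M$ stay bounded on bounded time intervals. By Lemma \ref{lm1}, so do $S$, $R$, $Q$ and $I$, in that order. Since $\|u_y\|^2\le e^QI$, the solution is global. The strong Markov property follows from pathwise uniqueness as usual.

Put $n=U(z)^{1/2}$, $n_t=ne^{-c_0t}$, and $Z^*(t)=\sup_{[t,t+1]}Z$. We say that a process $Z\ge0$ \emph{relaxes} if, for every $k$, its $L^k(\Omega)$ norm is at most $C_ke^{C_kn}$ for all $t$, and at most $C_k$ for $t\ge Cn^2$, with $C$ independent of $k$. Sums and products of such processes relax. We must show that $U^*$ and $\int_t^{t+1}D\,ds$ relax. The letter $\CG$ denotes a random variable, which may change from line to line, such that $\PP\{\CG>\lambda\}\le Ce^{-c\lambda^2}$.

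\emph{Step 1: the energy.} By Lemma \ref{lm1}(1), $S(t)\le Cn_t+C+\int_0^te^{-c_0(t-s)}dM_1$. Then \eqref{gauss} gives
\begin{equation}\label{eS}
S^*(t)\le Cn_t+\CG.
\end{equation}

\emph{Step 2: the maximum of the density.} Apply \eqref{rep} with $t_0=(t-1)^+$, and use \eqref{eY}, \eqref{gauss} and \eqref{eS}. With $\lambda=C\sup_{[t_0,t]}S^2\ge1$ we find
$$
v^\gamma(t)\ge e^{-Cn_t-\CG}\Big[v^\gamma(t_0)e^{-\lambda(t-t_0)}+\frac{\gamma A}\lambda\big(1-e^{-\lambda(t-t_0)}\big)\Big].
$$
The bracket is at least $c/\lambda$ if $t\ge1$, and at least $\min(e^{-\gamma n},\gamma A/\lambda)$ if $t<1$. These bounds are uniform on unit time intervals, so
\begin{equation}\label{eR}
\log R^*(t)\le Cn_t+\CG.
\end{equation}
In particular $S^*$ and $R^*$ relax.

\emph{Step 3: the density gradient.} Let
$$
\Xi(t)=\sup_{y}\sup_{s\le t}\Big(Y(t)-Y(s)+\frac A2(t-s)\Big).
$$
By \eqref{eY}, the expression inside is at most $\|u(t)\|+\|u(s)\|+\|M(t)-M(s)\|_\infty-\frac A2(t-s)$. By convexity in $s$, we have $Cn_s-\frac A4(t-s)\le Cn_t+(Cn-At/4)^+$. We apply \eqref{gauss} and \eqref{eS} on the ranges $j\le t-s\le j+1$ and sum over $j$. This shows that, for $\lambda\ge1$,
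\begin{equation}\label{eXi}
\PP\big\{\Xi(t)>Cn_t+(Cn-At/4)^++\lambda\big\}\le C\sum_{j\ge0}e^{-c(\lambda+j)^2/(j+1)}\le Ce^{-c\lambda}.
\end{equation}
Since $\theta_t=F+p$, we have $\Phi(s,t)=v^{-\gamma}(t)v^\gamma(s)e^{\gamma(Y(t)-Y(s))}$. Inserting \eqref{rep} for $v^\gamma(s)$, with $t_0=0$, gives
\begin{align*}
\Phi(s,t)&\le R(t)^\gamma e^{\gamma\Xi(t)}\big(e^{\gamma(n-At/2)}+2e^{-\gamma A(t-s)/2}\big)\\
&\le3R(t)^\gamma e^{\gamma\Xi(t)+\gamma(n-At/4)^+}e^{-\gamma A(t-s)/4}.
\end{align*}
By \eqref{eR} and \eqref{eXi}, a small fixed power of the right side is integrable. Since also $\Phi\le1$, we obtain
$$
\big\|\sup\nolimits_y\Phi(s,t)\big\|_{L^k(\Omega)}\le C_ke^{-c_k(t-s)}\qquad\text{for }t\ge Cn.
$$
The same bound holds for all $t$ with an extra factor $e^{Cn}$. By \eqref{eY}, the $L^k(\Omega)$ norm of $\|Y_y(t)-Y_y(s)\|$ is at most $C_k(1+n_s+\sqrt{t-s})$. Now \eqref{repy} with $t_0=0$, \eqref{eR} and H\"older's inequality yield
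$$
\|Q(t)\|_{L^k(\Omega)}\le C_k\Big(ne^{-c_kt}+\int_0^te^{-c_k(t-s)}e^{Cn_s}ds\Big)\qquad\text{for }t\ge Cn,
$$
and again the bound holds for all $t$ with an extra factor $e^{Cn}$. If $t\ge n^2$, then $n_s\le C$ on $[t/2,t]$, and the integral over $[0,t/2]$ is at most $C_ke^{Cn-c_kn^2/2}\le C_k$. So $Q$ relaxes. Finally, \eqref{repy} started at time $t$ gives
$$Q^*(t)\le Q(t)+CR^*(t)^\gamma\sup_{s,s'\in[t,t+1]}\|Y_y(s')-Y_y(s)\|,$$
so $Q^*$ relaxes as well.

\emph{Step 4: the velocity gradient.} Let $\mathsf f=1+R^2\CE^5+R^{2\gamma}Q^2$. We have shown that $\mathsf f^*$ relaxes. From \eqref{eI}, the bound $D\ge I$, and It\^o's formula for $I^k$ with $k\ge2$,
$$
\E I(t)^k\le e^{-ct}n^{2k}+C_k\int_0^te^{-c(t-s)}\,\E\,\mathsf f(s)^k\,ds.
$$
Splitting the integral at $t/2$ as before shows that $I$ relaxes. We then integrate \eqref{eI} over $[t,t+1]$ and apply the Burkholder--Davis--Gundy inequality. It follows that $I^*$ and $\int_t^{t+1}D\,ds$ relax.
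\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s:coup}

In this section we compare two solutions. The comparison without feedback proves Theorem \ref{thm2}. The comparison with feedback is the main ingredient of Theorem \ref{thm3}. In both, the growth of the difference is governed by
$$
\Lambda=1+\|u_x\|_\infty+\|p\|_\infty,\qquad\CK=\Lambda^2+R^3(1+Q)^3.
$$
We first bound the time averages of $\CK$.

\begin{lm}\label{lmK}
There is $K_*=K_*(A,\gamma,B)\ge1$ such that, for $U(z)\le L$, $s\ge1$ and all $k$,
$$
\PP_z\Big\{\int_0^t\CK\,dt'>K_*t\ \text{ for some }t\ge s\Big\}\le C_{k,L}\,s^{-k}.
$$
\end{lm}

\begin{proof}
Let $\CK_j=\int_j^{j+1}\CK\,dt$. By \eqref{elem} and Theorem \ref{thm1}, all moments of $\CK_j$ are bounded uniformly in $j$. Moreover, there is $K_0=K_0(A,\gamma,B)$ such that $\E[\CK_j\mid\F_{j-\ell}]\le K_0$ whenever $C_*U(z_{j-\ell})\le\ell$.

Given an integer $n$, take $\ell=\lfloor\sqrt n\rfloor$. Group the terms of
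$$\sum_{\ell\le j<n}\big(\CK_j-\E[\CK_j\mid\F_{j-\ell}]\big)$$
by the residue of $j$ modulo $\ell+1$. Each group is a sum of martingale differences. By Burkholder's inequality, the whole sum has $L^k$ norm at most $C_{k,L}n^{3/4}$. The same bound holds for $\sum_{j<\ell}\CK_j$. Also, $C_*U(z_j)\le\ell$ for all $j<n$, except on an event of probability at most $C_{k,L}n\ell^{-k}$. Hence $\PP\{\sum_{j<n}\CK_j>(K_0+1)n\}$ decays faster than any power of $n$. Sum over $n\ge s$ and take $K_*=2(K_0+1)$.
\end{proof}

Let $(v,u)$ solve \eqref{lag}. Consider a second, controlled system
\begin{equation}\label{coup}
\wdt v_t=\wdt u_y,\qquad d\wdt u=\big(\wdt F_y+h(t,\wdt X)\big)dt+\sigma(\wdt X)\,dW,\qquad \wdt F=\wdt u_y/\wdt v-A\wdt v^{-\gamma}.
\end{equation}
The symbols $\partial_x$, $dx$, $\rho$, $p$, $\Lambda$ and $\CK$ always refer to the first solution. For a large parameter $J$, define the following functions of $(t,y)$:
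$$
\xi=\wdt X-X,\qquad r=\xi_x=\frac{\wdt v}v-1,\qquad\chi=\wdt u-u+J\xi,\qquad g=J^8\chi-J^2\xi.
$$
The functions $\xi$, $\chi$ and $g$ vanish at $y=0,1$. Let $\mathsf P_N$ be the orthogonal projection of $L^2(0,1)$ onto the first $N$ sine modes. The feedback is
\begin{equation}\label{eh}
h=-\mathsf P_N\big(g\circ\wdt X^{-1}\big).
\end{equation}
It is a locally Lipschitz term of lower order, so the local existence argument of Section \ref{s:mom} applies to \eqref{coup}.

For $\kappa\in(0,1)$ let
$$m=m(\rho)=\kappa+\frac\rho{1+\kappa\rho},\qquad G(r)=r-\log(1+r),$$
and define
\begin{equation}\label{eV}
V=\int mG(r)\,dx+\int\Big(m\chi\xi+\frac{J^8}2m\xi^2+\frac1{2J^3}\chi^2\Big)dy.
\end{equation}
Put
$$V_1=\int mr^2dx,\qquad V_2=J^8\int m\xi^2dy,\qquad V_3=J^{-3}\|\chi\|^2.$$
We have $\kappa\le m\le\kappa+\kappa^{-1}$, and $r^2/3\le G(r)\le r^2$ for $|r|\le\frac12$. We always take $J^5\ge4(\kappa+\kappa^{-1})$. Then $\int m|\chi\xi|\,dy\le\frac14(V_2+V_3)$, and so
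\begin{equation}\label{equiv}
\tfrac14(V_1+V_2+V_3)\le V\le V_1+V_2+V_3\qquad\text{if }\|r\|_\infty\le\tfrac12.
\end{equation}

The next lemma is the central estimate.

\begin{lm}\label{lmV}
There are $a>0$, $\kappa$, $J$ and $N$, depending only on $A,\gamma,B$, with the following property. If $h$ is given by \eqref{eh}, then, as long as $\|r\|_\infty\le\frac12$, the drift of $V$ is at most $\Gamma V$, where
$$\Gamma=16a\Big(\frac{\CK}{2K_*}-1\Big).$$
If instead $h=0$, the same holds with $\Gamma=C\CK$.
\end{lm}

\begin{proof}
In this proof $C$ may depend on $\kappa$, but not on $J$ or $N$. Let $\hat F=\wdt F-F$, $\hat\sigma=\sigma(\wdt X)-\sigma(X)$ and $\mathsf e=h(t,\wdt X)+g$. Subtracting \eqref{lag} from \eqref{coup} gives
$$
\xi_t=\chi-J\xi,\qquad d\chi=\big(\hat F_y-(J^8-J)\chi+\mathsf e\big)dt+\hat\sigma\,dW.
$$
With $\psi(r)=1-(1+r)^{-\gamma}$ we also have
\begin{equation}\label{eF}
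\hat F=\frac{r_t}{1+r}+p\,\psi(r),\qquad r_t=\chi_x-Jr-u_xr.
\end{equation}
Note that $m_t=-\rho m'u_x$, $(mv)_t=(m-\rho m')u_xv$ and $G'(r)=r/(1+r)$. The drifts of the four terms in \eqref{eV} are therefore
\begin{align*}
&\int mr\big(\hat F-p\psi(r)\big)dx+\int(m-\rho m')u_xG(r)\,dx,\\
&-\int\hat F(mr+m_x\xi)\,dx+\int\big(m\chi^2-J^8m\chi\xi+m_t\chi\xi+m\xi\mathsf e\big)dy,\\
&\int\Big(J^8m\chi\xi+\frac{J^8}2m_t\xi^2\Big)dy-JV_2,\\
&-J^{-3}\int\hat F\chi_x\,dx-(J^8-J)V_3+J^{-3}\int\Big(\chi\mathsf e+\frac12|\hat\sigma|^2\Big)dy.
\end{align*}
The terms $\int mr\hat F\,dx$ and $J^8\int m\chi\xi\,dy$ cancel. The sum is $T_1+T_2+T_3+T_4$, where
\begin{align*}
T_1&=-\int mp\,r\psi(r)\,dx+\int(m-\rho m')u_xG(r)\,dx,\\
T_2&=-JV_2-(J^8-J)V_3+\int\Big(m\chi^2+m_t\chi\xi+\frac{J^8}2m_t\xi^2\Big)dy,\\
T_3&=-\int\hat F\,(J^{-3}\chi_x+m_x\xi)\,dx,\\
T_4&=\int\Big(\mathsf e\,(m\xi+J^{-3}\chi)+\frac1{2J^3}|\hat\sigma|^2\Big)dy.
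\end{align*}

\emph{The term $T_1$.} Since $\gamma\ge1$, we have $r\psi(r)\ge r^2/(1+r)\ge\frac23r^2$. Also $0\le\rho m'\le m$, and
$$
\frac{m-\rho m'}m\le\min\Big(1,\frac\kappa\rho+\kappa^2+\kappa\rho\Big)\le\omega:=\min(1,3\kappa e^Q).
$$
As $p\ge Ae^{-\gamma Q}$, it follows that
$$T_1\le\big(-\tfrac23Ae^{-\gamma Q}+\omega\Lambda\big)V_1.$$

\emph{The term $T_2$.} We have $\int m\chi^2dy\le CJ^3V_3$ and $|m_t|\le\Lambda m$. For large $J$ this gives
$$
T_2\le(\Lambda-J)(V_2+V_3)\le\Big(-\frac J2+\frac{\Lambda^2}{2J}\Big)(V_2+V_3).
$$

\emph{The term $T_3$.} By \eqref{eF}, $|\hat F-\chi_x/(1+r)|\le CJ\Lambda|r|$. Young's inequality yields
$$
T_3\le-\frac1{3J^3}\|\chi_x\|_x^2+\frac CJ\Lambda^2\|r\|_x^2+CJ^3\|m_x\xi\|_x^2.
$$
The last norm must be estimated without a lower bound on $\rho$. Since $|m_x|\le\rho^2|\theta_y|$, we have $\|m_x\xi\|_x^2\le Q^2\|\rho^3\xi^2\|_\infty$. Using $\xi(t,0)=0$ and $\|\xi\|_\infty\le\|r\|_x$, we get
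$$
\|\rho^3\xi^2\|_\infty\le\int\big(2\rho^2|\xi r|+3\rho^3|\theta_y|\xi^2\big)dy\le3R^3(1+Q)\,\|\xi\|\,\|r\|_x.
$$
By \eqref{equiv}, $\|\xi\|\le CJ^{-4}V^{1/2}$ and $\|r\|_x\le CV^{1/2}$. Hence
$$T_3\le-\frac1{3J^3}\|\chi_x\|_x^2+\frac CJ\CK V.$$

\emph{The term $T_4$.} For $f\in H^1_0$, the sine series gives $\|f-\mathsf P_Nf\|_\infty\le\frac{\sqrt2}\pi N^{-1/2}\|f'\|_{L^2}$. For $f=g\circ\wdt X^{-1}$ we have $\|f'\|_{L^2}^2=\int g_x^2(1+r)^{-1}dx\le2\|g_x\|_x^2$. Therefore
\begin{equation}\label{ee}
\|\mathsf e\|_\infty\le N^{-1/2}J^8\big(\|\chi_x\|_x+\|r\|_x\big).
\end{equation}
Moreover $\int|m\xi+J^{-3}\chi|\,dy\le CV^{1/2}$ and $|\hat\sigma|\le C|\xi|$. With $N=\lceil J^{20}\rceil$ we obtain
$$
T_4\le CJ^{-2}\big(\|\chi_x\|_x+V^{1/2}\big)V^{1/2}\le\frac1{3J^3}\|\chi_x\|_x^2+\frac CJV.
$$

We add the four bounds and use \eqref{equiv}. The drift of $V$ is at most
\begin{equation}\label{drift}
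\Big(-\frac23\min(1,Ae^{-\gamma Q})+4\omega\Lambda+\frac CJ\CK\Big)V.
\end{equation}
It remains to choose the parameters. Define $a$ by $16a=\frac23\min(1,Ae^{-4\gamma K_*})$. Since $Q\le\CK$, the first term in the bracket is at most $-16a+4a\CK/K_*$. This is checked separately for $\CK\le4K_*$ and for $\CK>4K_*$. In the same way, using $1\le\Lambda\le\CK^{1/2}$, we have
$$\omega\Lambda\le(\lambda^{-1/2}+3\kappa e^\lambda)\CK\qquad\text{for every }\lambda>0.$$
Choose $\lambda$ large, then $\kappa$ small, and then $J$ large, so that the last two terms in the bracket of \eqref{drift} add up to at most $4a\CK/K_*$. This proves the first claim.

If $h=0$, then $\mathsf e=g$ and \eqref{ee} holds without the factor $N^{-1/2}$. With $J$ now fixed, this only adds a constant to the bracket in \eqref{drift}.
\end{proof}

From now on $a,\kappa,J,N$ are fixed as in Lemma \ref{lmV}. We next show that two nearby solutions can be kept together forever, with high probability and at a small cost.

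\begin{prop}\label{prop}
Suppose that the noise excites $N$ modes. For all $L\ge3$ and $\eps\in(0,1)$ there is $\delta_0>0$ with the following property. Let $U(z),U(z')\le L$ and $d(z,z')\le\delta_0$, and let $z_t$ be the solution started at $z$. Then there are an adapted process $\wdt z_t$, a stopping time $\tau$, and a uniformly integrable positive martingale $Z$ with $Z_0=1$, such that:
\begin{enumerate}
\item under $\QQ=Z_\infty\PP$, the process $\wdt z$ is the solution of \eqref{main} started at $z'$, driven by some $(\F_t)$-Brownian motions;
\item $\E Z_t^{-1}\le3$ and $\E|Z_t/Z_s-1|\le2\eps e^{-as}$ for $0\le s\le t\le\infty$;
\item $\E[d(z_t,\wdt z_t);\,t<\tau]\le\eps e^{-at}$ for $t\ge0$;
\item $\PP\{\tau<\infty\}\le\eps$, and $\PP\{s<\tau<\infty\}\le C_{k,L}s^{-k}$ for $s\ge1$ and all $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Solve \eqref{coup}--\eqref{eh} from $z'$, and let $\wdt Q=\|\wdt\theta_y\|$. For small $\delta>0$, let the separation time be $\tau=\tau_1\wedge\tau_2\wedge\tau_3$, where
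\begin{gather*}
\tau_1=\inf\{t:V\ge\delta^2e^{-4at}\},\qquad
\tau_2=\inf\{t:Q+\wdt Q\ge\tfrac12\log(1/\delta)+at\},\\
\tau_3=\inf\{t:\|r\|_\infty\ge\tfrac12\}.
\end{gather*}
After $\tau$ we set $h=0$. We will choose $\delta$ first and $\delta_0$ afterwards. On the compact set $\{U\le L\}$, convergence for $d$ implies uniform convergence of $(\rho,u)$, and hence of $(X,\theta,u)$ as functions of $y$. So $V(0)$ and $\|r(0)\|_\infty$ tend to $0$ with $\delta_0$, uniformly in $z$ and $z'$. In particular we may assume that $\tau>0$ and $V(0)\le\delta^2$.

\emph{Before separation.} For $t\le\tau$ we have
\begin{equation}\label{bar}
Ve^{2(Q+\wdt Q)}\le\delta e^{-2at}.
\end{equation}
The function $\eta=\wdt\theta-\theta=\log(1+r)$ vanishes somewhere, because $\int\wdt v\,dy=\int v\,dy$. Therefore
$$
\|\eta\|_\infty^4\le4\|\eta\|^2\|\eta_y\|^2\le CRV(Q+\wdt Q)^2\le C\delta.
$$
Thus, for small $\delta$, separation never occurs through $\tau_3$.

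Next, by \eqref{bar},
$$\|h\|_{L^2}^2\le\int g^2\wdt v\,dy\le Ce^{\wdt Q}V\le C\delta e^{-2at}.$$
Since the noise excites $N$ modes, we can write $h=\sum_i\alpha_i\sigma_i$, where $\alpha$ depends linearly on $h$ and $|\alpha|_{\ell^2}\le C_\sigma\|h\|_{L^2}$. For small $\delta$ we obtain the deterministic bound $\int_s^\infty|\alpha|^2dt\le\eps^2e^{-2as}$. Set
$$Z_t=\exp\Big(-\int_0^t\alpha\,dW-\frac12\int_0^t|\alpha|^2ds\Big).$$
Then $\E Z_t^{-1}\le e^{\eps^2}$ and $\E(Z_t/Z_s-1)^2\le\exp(\eps^2e^{-2as})-1$, which gives (2). By Girsanov's theorem, $W+\int\alpha\,dt$ is a family of independent Brownian motions under $\QQ$. With this noise, \eqref{coup} is the uncontrolled equation. As $\QQ$ is equivalent to $\PP$, the process $\wdt z$ does not explode, and (1) holds.

To prove (3), we compare the two Eulerian states at the point $\wdt X(t,y)$. There the velocities differ by at most $|\chi-J\xi|+I^{1/2}|\xi|^{1/2}$. The densities differ by at most $2R|r|+R^{3/2}Q|\xi|^{1/2}$. For $t<\tau$ this gives
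\begin{equation}\label{dist}
d(z_t,\wdt z_t)\le C\big(e^{\wdt Q/2}V^{1/2}+U(z_t)^2V^{1/4}\big)\le CU(z_t)^2\delta^{1/2}e^{-at}.
\end{equation}
By Theorem \ref{thm1}, (3) holds for small $\delta$.

\emph{The probability of separation.} If $s\le\tau=\tau_2<\infty$, then $Q$ or $\wdt Q$ reaches $\frac14\log(1/\delta)+at/2$ at some time $t\ge s$. We apply Theorem \ref{thm1} on unit time intervals, to $Q$ under $\PP$ and to $\wdt Q$ under $\QQ$. By (2), $\PP(E)\le(3\QQ(E))^{1/2}$ for every event $E$. Hence, for all $k$,
\begin{equation}\label{tau2}
\PP\{s\le\tau=\tau_2<\infty\}\le C_{k,L}\big(s+\log(1/\delta)\big)^{-k},\qquad s\ge0.
\end{equation}
Fix $\delta$ so small that all the preceding requirements hold and $\PP\{\tau=\tau_2<\infty\}\le\eps/3$.

By Lemma \ref{lmV}, the process $V\exp(-\int_0^t\Gamma\,ds)$ stopped at $\tau$ is a nonnegative supermartingale. Write
$$\int_0^t\Gamma\,ds=-8at+\Theta(t),\qquad \Theta(t)=\frac{8a}{K_*}\Big(\int_0^t\CK\,ds-K_*t\Big).$$
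If $\tau=\tau_1<\infty$, the supermartingale reaches the value $\delta^2e^{4a\tau-\Theta(\tau)}$. The maximal inequality gives, for $s,\lambda\ge0$,
\begin{equation}\label{tau1}
\PP\{s\le\tau=\tau_1<\infty\}\le\PP\Big\{\sup_{t\ge s}\Theta(t)>\lambda\Big\}+e^{\lambda-4as}\,\frac{V(0)}{\delta^2}.
\end{equation}
By Lemma \ref{lmK} and Theorem \ref{thm1}, the variables $\sup_{t\ge0}\Theta(t)$ are tight, uniformly over $U(z)\le L$. Take $s=0$ in \eqref{tau1}. Choose $\lambda$ large and then $\delta_0$ small, so that each term on the right is at most $\eps/3$. This proves the first half of (4). The second half follows from \eqref{tau2}, from \eqref{tau1} with $\lambda=0$, and from Lemma \ref{lmK}.
\end{proof}

We now deduce existence. As in \cite{CGT21}, we use the Krylov--Bogolyubov argument with a restricted form of the Feller property.

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $t$ and a bounded Lipschitz function $f$. We claim that $P_tf$ is continuous on each set $\{U\le L\}$. Let $z_s$ and $\wdt z_s$ be the solutions started at two points $z,z'$ of this set, with the same noise and $h=0$. Define $\tau$ as above. The exclusion of $\tau_3$ and the bounds \eqref{dist} and \eqref{tau2} remain valid, with $\QQ=\PP$. The second part of Lemma \ref{lmV} gives
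$$
\PP\{\tau=\tau_1\le t\}\le\PP\Big\{C\int_0^t\CK\,ds>\lambda\Big\}+e^{\lambda+4at}\,\frac{V(0)}{\delta^2}.
$$
Let $z'\to z$, then $\lambda\to\infty$, and then $\delta\to0$. We find that $d(z_t,\wdt z_t)\to0$ in probability, which proves the claim.

By Theorem \ref{thm1}, the measures $\mu_T=\frac1T\int_0^TP_s(z,\cdot)\,ds$ satisfy $\sup_T\mu_T\{U>L\}\to0$ as $L\to\infty$. They are therefore tight. Let $\mu$ be a weak limit along a sequence $T\to\infty$. By Tietze's theorem, $P_tf$ agrees on $\{U\le L\}$ with a continuous function bounded by $\sup|f|$. Letting $L\to\infty$, we get $\mu_T(P_tf)\to\mu(P_tf)$ along the sequence. Since $\mu_T(P_tf)-\mu_T(f)\to0$, the measure $\mu$ is invariant.

If $\mu$ is any invariant probability measure, then Fatou's lemma and Theorem \ref{thm1} give
$$\mu(U^k\wedge\lambda)\le\int\limsup_{t\to\infty}P_t(U^k\wedge\lambda)\,d\mu\le C_k.$$
Now let $\lambda\to\infty$.
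\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{s:mix}

Let $z_*=(1,0)$ be the rest state, for which $U(z_*)=2$. For $\delta_0>0$ put
$$O=\{z:\ U(z)\le3,\ d(z,z_*)\le\delta_0/2\}.$$
For two solutions $z_t,z_t'$ driven by the same noise, let $T_O$ be the first time at which both lie in $O$. We first show that this time is bounded with positive probability. The proof uses the effective velocity $u-\theta_y$, which goes back to Kanel' \cite{K68}.

\begin{lm}\label{lmO}
For all $L$ and $\delta_0$ there are $T<\infty$ and $p_0>0$ such that $\PP\{T_O\le T+1\}\ge p_0$ whenever $U(z_0),U(z_0')\le L$.
\end{lm}

\begin{proof}
The process $\zeta(t,x)=\sum_i\sigma_i(x)W_i(t)$ is a Wiener process in $H^2\subset C^1$. Hence, for all $T$ and all $\beta\in(0,1)$, the event $\{\sup_{t\le T+1}\|\zeta(t)\|_{C^1}\le\beta\}$ has positive probability. We work on this event.

For either solution let $\hat u=u-\zeta(t,X)$ and $w=\hat u-\theta_y$. Then $\hat u_t=F_y-u\zeta_x$ and $w_t=-p_y-u\zeta_x$. The functional $H=\int(\frac12\hat u^2+\frac12w^2+2\Pi)\,dy$ satisfies
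\begin{align*}
\frac{dH}{dt}&=-I-\gamma\int p\,\theta_y^2\,dy+\int(u_x-2p)\zeta_x\,dx-\int u\zeta_x(\hat u+w)\,dy\\
&\le-\frac I2-\gamma\int p\,\theta_y^2\,dy+C\beta(1+H).
\end{align*}
Initially $H\le CL$. As long as $H\le CL+1$, the quantity $Q\le\|\hat u\|+\|w\|$ is bounded, so $\rho$ is bounded above and below. Then $\int\Pi\,dy\le C_LQ^2$, and so $H\le C_L(I+Q^2+\beta)$. Therefore
$$\frac{dH}{dt}+\frac I4\le-c_LH+C_L\beta.$$
For small $\beta$, the bound $H\le CL+1$ thus persists up to time $T+1$, and
$$
\sup_{[T,T+1]}H+\int_T^{T+1}I\,dt\le C_L\big(e^{-c_LT}+\beta\big).
$$
Add these bounds for the two solutions, and take $T$ large and $\beta$ small. At some common time in $[T,T+1]$, both solutions then have $Q$ and $I$ as small as we wish. At that time both lie in $O$.
\end{proof}

\begin{lm}\label{lmT}
Let $z_0,z_0'$ be $\F_0$-measurable, and suppose that
$$\sup_{t\ge0}\E\big(U(z_t)^k+U(z_t')^k\big)\le m_k<\infty\qquad\text{for all }k.$$
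Then $\PP\{T_O>t\}\le Ct^{-k}$ for all $k$ and $t\ge1$, where $C$ may also depend on $k$, $\delta_0$ and the sequence $(m_j)$.
\end{lm}

\begin{proof}
Let $\ell=\sqrt t$. By Theorem \ref{thm1} and Markov's inequality, there is $L_0=L_0(A,\gamma,B)$ with the following property. If both solutions have $C_*U\le\ell$ at time $s$, then with conditional probability at least $\frac12$ both have $U\le L_0$ at time $s+\ell$. Take $T$ and $p_0$ from Lemma \ref{lmO} with $L=L_0$.

Divide $[0,t]$ into intervals of length $\ell+T+1$. Consider an interval at whose start both solutions have $C_*U\le\ell$. With conditional probability at least $p_0/2$, the pair visits $O\times O$ during that interval. Hence, for every $j$,
$$
\PP\{T_O>t\}\le(1-p_0/2)^{\lfloor t/(\ell+T+1)\rfloor}+t\,m_j(C_*/\ell)^j.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $N$ be as in Lemma \ref{lmV}. Fix $k$ and put $\eps=2^{-k-3}$. Let $\delta_0$ be given by Proposition \ref{prop} for this $\eps$ and $L=3$, and define $O$ accordingly. In this proof constants may depend on $k$ and $\sigma$, but not on $f$. For $f$ as in the theorem, set
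$$
\Delta(t)=\sup_{t'\ge t}\ \sup_{z,z'\in O}|P_{t'}f(z)-P_{t'}f(z')|.
$$
The strong Markov property of the pair gives, for arbitrary $z,z'\in\CX$ and $0\le s\le t$,
\begin{equation}\label{markov}
|P_tf(z)-P_tf(z')|\le\Delta(t-s)+2\PP_{z,z'}\{T_O>s\}.
\end{equation}

We first prove that $\Delta(t)\le Ct^{-k}$. Let $t\ge4$ and $s=t/4$. Define
$$\varphi=P_{t-s}f-P_{t-s}f(z_*),\qquad \Psi(z)=\PP_{z,z_*}\{T_O>s\}.$$
By \eqref{markov}, $|\varphi|\le\Delta(t/2)+2\Psi$. For $z,z'\in O$, Proposition \ref{prop}(1) gives
\begin{align*}
P_tf(z')-P_tf(z)&=\E[Z_s\varphi(\wdt z_s)]-\E\varphi(z_s)\\
&=\E[(Z_s-1)\varphi(\wdt z_s)]+\E[\varphi(\wdt z_s)-\varphi(z_s);\,\tau\le s]
+\E[\varphi(\wdt z_s)-\varphi(z_s);\,\tau>s].
\end{align*}
By parts (2) and (4) of the proposition, the sum of the first two terms is at most
$$4\eps\Delta(t/2)+2\E[(Z_s+2)\Psi(\wdt z_s)]+2\E\Psi(z_s)$$
in absolute value. By Theorem \ref{thm1}, Lemma \ref{lmT} applies to the initial pair $(z_s,z_*)$ under $\PP$ and to $(\wdt z_s,z_*)$ under $\QQ$, uniformly in $s$. So $\E\Psi(z_s)$ and $\E[Z_s\Psi(\wdt z_s)]$ decay faster than any power of $t$. The same is true of $\E\Psi(\wdt z_s)\le(3\E[Z_s\Psi(\wdt z_s)])^{1/2}$.

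For the third term, Bayes' formula gives $P_{t-s}f(\wdt z_s)=\E[(Z_t/Z_s)f(\wdt z_t)\mid\F_s]$. The absolute value of this term is therefore at most
$$
\E|Z_t/Z_s-1|+2\PP\{s<\tau\le t\}+\E[d(z_t,\wdt z_t);\,t<\tau]\le Ct^{-k}.
$$
The resulting bound is nonincreasing in $t$, so
$$\Delta(t)\le2^{-k-1}\Delta(t/2)+Ct^{-k},\qquad t\ge4.$$
This means that $t^k\Delta(t)\le\frac12(t/2)^k\Delta(t/2)+C$. As $\Delta\le2$, iteration shows that $t^k\Delta(t)$ is bounded.

Now let $\mu$ be any invariant probability measure; one exists by Theorem \ref{thm2}. Let $U(z)\le L$ and $s\ge0$. By Theorems \ref{thm1} and \ref{thm2}, Lemma \ref{lmT} applies to the initial law $P_s(z,\cdot)\otimes\mu$, uniformly in $s$. We integrate \eqref{markov} against this law, with $t/2$ in place of $s$ there, and obtain
\begin{equation}\label{final}
\E_z|P_tf(z_s)-\mu(f)|\le C_Lt^{-k},\qquad s\ge0,\ t\ge1.
\end{equation}
The case $s=0$ is \eqref{e-thm3}. It shows that $\mu(f)=\lim_{t\to\infty}P_tf(z_*)$ for every invariant $\mu$. Bounded Lipschitz functions determine a measure, so $\mu$ is unique.

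Finally, \eqref{final} with $k=2$ and the Markov property give
$$\E_z\Big(\frac1t\int_0^tf(z_s)\,ds-\mu(f)\Big)^2\le\frac{C_L}t.$$
By the Borel--Cantelli lemma, the time averages converge to $\mu(f)$ almost surely along $t=j^2$. Since $f$ is bounded, they converge along all $t$. The space $(\CX,d)$ is separable, so a countable family of bounded Lipschitz functions determines weak convergence. This proves the last assertion.
\end{proof}

\begin{thebibliography}{BFHM19}

\bibitem[BFH18]{BFH18} D. Breit, E. Feireisl and M. Hofmanov\'a, \emph{Stochastically forced compressible fluid flows}, De Gruyter, Berlin, 2018.

\bibitem[BFHM19]{BFHM19} D. Breit, E. Feireisl, M. Hofmanov\'a and B. Maslowski, \emph{Stationary solutions to the compressible Navier--Stokes system driven by stochastic forces}, Probab. Theory Related Fields \textbf{174} (2019), 981--1032.

\bibitem[CGT21]{CGT21} M. Coti Zelati, N. Glatt-Holtz and K. Trivisa, \emph{Invariant measures for the stochastic one-dimensional compressible Navier--Stokes equations}, Appl. Math. Optim. \textbf{83} (2021), 1487--1522.

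\bibitem[DO05]{DO05} A. Debussche and C. Odasso, \emph{Ergodicity for a weakly damped stochastic non-linear Schr\"odinger equation}, J. Evol. Equ. \textbf{5} (2005), 317--356.

\bibitem[EMS01]{EMS01} W. E, J. C. Mattingly and Ya. Sinai, \emph{Gibbsian dynamics and ergodicity for the stochastically forced Navier--Stokes equation}, Comm. Math. Phys. \textbf{224} (2001), 83--106.

\bibitem[FFH21]{FFH21} F. Fanelli, E. Feireisl and M. Hofmanov\'a, \emph{Ergodic theory for energetically open compressible fluid flows}, Phys. D \textbf{423} (2021), 132914.

\bibitem[GMR17]{GMR17} N. Glatt-Holtz, J. C. Mattingly and G. Richards, \emph{On unique ergodicity in nonlinear stochastic partial differential equations}, J. Stat. Phys. \textbf{166} (2017), 618--649.

\bibitem[Hai02]{H02} M. Hairer, \emph{Exponential mixing properties of stochastic PDEs through asymptotic coupling}, Probab. Theory Related Fields \textbf{124} (2002), 345--380.

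\bibitem[HM06]{HM06} M. Hairer and J. C. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. \textbf{164} (2006), 993--1032.

\bibitem[HHNN23]{HHNN23} A. Hening, N. T. Hieu, D. H. Nguyen and N. N. Nguyen, \emph{Stochastic nutrient-plankton models}, arXiv preprint, March 2023.

\bibitem[Kan68]{K68} Ya. I. Kanel', \emph{On a model system of equations of one-dimensional gas motion}, Differ. Uravn. \textbf{4} (1968), 721--734.

\bibitem[KS77]{KaS77} A. V. Kazhikhov and V. V. Shelukhin, \emph{Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas}, J. Appl. Math. Mech. \textbf{41} (1977), 273--282.

\bibitem[KS12]{KS12} S. Kuksin and A. Shirikyan, \emph{Mathematics of two-dimensional turbulence}, Cambridge University Press, 2012.

\bibitem[Pin94]{P94} I. Pinelis, \emph{Optimum bounds for the distributions of martingales in Banach spaces}, Ann. Probab. \textbf{22} (1994), 1679--1706.

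\bibitem[TF97]{TF97} E. Tornatore and H. Fujita Yashima, \emph{One-dimensional stochastic equations for a viscous barotropic gas}, Ricerche Mat. \textbf{46} (1997), 255--283.

\end{thebibliography}
\end{document}
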